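\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\A}{{\bf A}}
\newcommand{\ba}{{\bf a}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\HN}{\mathcal{H}^N}
\newcommand{\one}{{\bf 1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The $BV$ regularizing effect in every dimension]{Scalar conservation laws with spatially dependent stochastic fluxes;\\[2pt] the $BV$ regularizing effect in every dimension}
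\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that scalar conservation laws with spatially dependent stochastic fluxes can turn bounded initial data instantly into functions of locally bounded variation, in any space dimension. Such an effect is classical for convex fluxes on the line, and it is impossible in higher dimensions for a homogeneous flux driven by one path. We give a geometric criterion for it and show that the criterion holds for a generic periodic analytic flux without stagnation points, driven by a single Brownian motion, in the presence of an arbitrary analytic deterministic flux. The same effect is obtained for Burgers equations with linear transport noise under a bracket condition, and for a class of deterministic equations. The estimates are uniform in the initial datum and for large times. The proof follows the area of the graph of the solution along the transport-collapse scheme and does not use averaging lemmas.
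\end{abstract}

\maketitle

\section{Introduction}

\noindent We study the regularity of the pathwise entropy solutions of
\begin{equation}\label{eq}
\begin{cases}
du+\dv \A_0(x,u)\,dt+\displaystyle\sum_{k=1}^d \dv \A_k(x,u)\circ dW^k=0 & \text{in } \R^N\times(0,\infty),\\
u=u^0 & \text{on } \R^N\times\{0\},
\end{cases}
\end{equation}
where $W^1,\dots,W^d$ are independent Brownian motions. These solutions were introduced by Lions, Perthame and Souganidis for homogeneous fluxes in \cite{LPS13}, and for a spatially dependent flux and one path in \cite{LPS14}, which is our starting point. Several paths were treated by Gess and Souganidis \cite{GS15}; see also \cite{DGHT}. A question that has accompanied the theory from the beginning \cite{LPSav} is how much regularity the equation produces, and whether the noise can produce more than the nonlinearity alone.

\smallskip

\noindent The model result is the theorem of Oleinik \cite{Ol}: if $N=1$ and the flux is uniformly convex, then bounded data become $BV$ at once. For $N\ge 2$ and $u_t+\dv \A(u)=0$, velocity averaging gives a fraction of a derivative (Lions, Perthame and Tadmor \cite{LPT}, Tadmor and Tao \cite{TT}), and a full derivative is out of reach. Indeed, small oscillations around a state $\bar u$ whose wave vector is orthogonal to $\A''(\bar u)$ hardly feel the nonlinearity. A smooth flux gains at most $1/N$ derivatives (Junca \cite{Ju}; see also \cite{CHJ}), and no $C^2$ flux has the $BV$ regularizing effect (Ghoshal and Jana \cite{GJ}). The same oscillations are present when time is replaced by a Brownian path.

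\smallskip

\noindent For stochastic fluxes, the averaging lemmas of \cite{LPSav}, Gess and Souganidis \cite{GS17} and Chouk and Gess \cite{CG} concern homogeneous fluxes and give fractional regularity. To our knowledge, a full derivative has been obtained only for convex fluxes on the line, by Gassiat and Gess \cite{GG} and by Hoel, Karlsen, Risebro and Storr{\o}sten \cite{HKRS}. Linear transport noise can restore well-posedness when the flux is irregular in $x$ \cite{GM}. If it is constant in space, however, it merely translates the solutions of the Burgers equation, which has been a standard example of the failure of regularization by noise \cite{Fl}.

\smallskip

\noindent We show here that spatial dependence changes this picture. In every dimension it can restore the Oleinik effect, in the form
\begin{equation}\label{main}
\Big(\E\,\esssup_{t\le s\le t+1}\big[\,|Du(\cdot,s)|(B_1(x_0))\big]^q\Big)^{1/q}\le C_q\,(1+t^{-\beta})
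\qquad (t>0,\ x_0\in\R^N,\ q\ge1),
\end{equation}
with constants that do not depend on the initial datum $0\le u^0\le 1$. The fluxes are periodic in $x$. The results are the following.

\smallskip

\noindent (a) For analytic fluxes, \eqref{main} holds unless there is a geometric obstruction, which we call a trap (Theorem \ref{th:main}).

\noindent (b) A generic flux $\A_1$ without stagnation points admits no trap, whatever the other fluxes are (Theorem \ref{th:generic}). Thus, among such fluxes, \eqref{main} is the rule for the equation of \cite{LPS14} with a Brownian path. It also follows that every deterministic law in our class with an analytic flux is regularized to $BV$ by an arbitrarily small stochastic flux with one Brownian motion.

\noindent (c) Linear transport noise gives \eqref{main} for equations of Burgers type under a bracket condition. The condition is also necessary when the noise is bracket generating (Theorem \ref{th:transport}).

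\noindent (d) The estimate holds for a class of deterministic equations (Theorem \ref{th:det}).

\smallskip

\noindent For instance, let $\sigma(x)=(1,\sin 2\pi x_1,\sin 4\pi x_1,\dots,\sin 2(N-1)\pi x_1)$. Then \eqref{main} holds, for every $N$, for each of the equations
\begin{equation}\label{examples}
\begin{cases}
du+[\,\p_{x_1}(u^2/2)+\sigma\cdot Du\,]\circ dW=0,\\[1mm]
du+\p_{x_1}(u^2/2)\,dt+\sigma\cdot Du\circ dW=0,\\[1mm]
u_t+\p_{x_1}(u^2/2)+\sigma\cdot Du=0.
\end{cases}
\end{equation}
The Burgers term alone gives no regularity at all in $x_2,\dots,x_N$, and the transport term alone is reversible.

\smallskip

\noindent The idea is as follows. As in \cite{LPS14}, the subgraph of $u$ is moved by the flow of the kinetic characteristics. If the total variation is very large, most of the area of the graph is almost vertical. It has to stay so, because the graph cannot overturn and the area of its horizontal projection is fixed. This forces the normal to be orthogonal to the directions of nonlinearity $\p_u^2\A_k$. A spatially dependent flow turns the normal away from this position, and so the area must be destroyed.

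\smallskip

\noindent The difficulty is that shocks move area in the kinetic variable $\xi$, in a way that we cannot control, and this motion could compensate for the turning of the normal. We therefore work only with quantities that are insensitive to it (Lemma \ref{lem:collapse}) and treat $\xi$ as an adversarial control. What defeats the control is that even one Brownian motion imposes \emph{two} constraints on the normal, one through the martingale part and one through the It\^o correction (Lemma \ref{lem:primary}).

\smallskip

\noindent Several tools are borrowed. The transport-collapse scheme is due to Brenier \cite{Br} and was adapted to rough fluxes by Gess, Perthame and Souganidis \cite{GPS}. The passage from one constraint to the next is in the spirit of Norris' lemma \cite{No} and of hypocoercivity \cite{Vi}. Traps are relatives of the singular extremals of control theory, and the count of jets in Section \ref{sec:generic} is inspired by Bonnard and Kupka \cite{BK}.

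\smallskip

\noindent We do not claim that the absence of traps is necessary in general, and we do not optimize $\beta$. Linear noise combined with a flux $\A_0(u)$ for which the direction of $\A_0''$ varies with $u$ is not covered.

\subsection*{Organization of the paper.}
Section \ref{sec:kinetic} contains the assumptions, the notion of solution and the scheme. In Section \ref{sec:tech} we prove the estimates on surface integrals on which everything else rests. The general criterion is stated and proved in Section \ref{sec:main}, and its genericity in Section \ref{sec:generic}. Section \ref{sec:transport} deals with transport noise and with deterministic equations.

\section{The kinetic formulation and the transport-collapse scheme}\label{sec:kinetic}

\noindent We write $W^0(t)=t$, $z=(x,\xi)\in\R^N\times\R$ and, for $0\le k\le d$,
$$
\ba_k(z)=\p_\xi \A_k(x,\xi),\qquad b_k(z)=\dv_x\A_k(x,\xi),\qquad V_k=(\ba_k,-b_k).
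$$
The bracket $[X,Y]=D_xY\,X-D_xX\,Y$ of two $\R^N$-valued fields is taken in $x$, for fixed $\xi$.

\subsection*{Assumptions.}
Throughout the paper
\begin{equation}\label{as:flux}
\A_k\in C^\infty(\R^N\times\R;\R^N)\ \text{ is $\mathbb Z^N$-periodic in $x$},\qquad b_k(x,0)=b_k(x,1)=0,
\end{equation}
and
\begin{equation}\label{as:data}
u^0\in L^1(\R^N),\qquad 0\le u^0\le 1 .
\end{equation}
Since $0$ and $1$ are solutions, only $\xi\in[0,1]$ matters, and we cut off the fluxes for large $|\xi|$. We say that the fluxes are \emph{analytic} if they are real analytic near $\R^N\times[0,1]$.

\subsection*{Pathwise entropy solutions.}
Let $\Phi_{s,t}$ be the flow of smooth diffeomorphisms generated by $dz=\sum_{k=0}^dV_k(z)\circ dW^k$; see \cite{Ku}. It preserves the Lebesgue measure, because $\dv_zV_k=0$, and it leaves the planes $\xi=0$ and $\xi=1$ invariant.

\smallskip

\noindent Fix a sample path and $T>0$. A nonnegative $u\in L^\infty((0,T);(L^1\cap L^\infty)(\R^N))$ is a pathwise entropy solution if there is a bounded measure $m\ge0$ on $\R^{N+1}\times[0,T]$ such that $\chi=\one_{\{0<\xi<u(x,t)\}}$ satisfies, in the sense of distributions and with the initial value given by $u^0$,
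\begin{equation}\label{kinetic}
\frac{d}{dt}\int \chi\,\rho\,dz=-\int \p_\xi\rho\; m\,dz
\qquad\text{whenever }\ \rho(\cdot,t)=\rho^0\circ\Phi_{t_0,t}^{-1},\ \ \rho^0\in C_c^\infty(\R^{N+1}).
\end{equation}
We use the following result of \cite{LPS14} (one path) and \cite{GS15} (geometric rough paths, here the Stratonovich lift of $(W^0,\dots,W^d)$). For almost every sample path, a pathwise entropy solution exists and is unique, and any two solutions satisfy
\begin{equation}\label{contraction}
\|u(\cdot,t)-v(\cdot,t)\|_1\le\|u^0-v^0\|_1\quad\text{for almost every } t.
\end{equation}

\begin{definition}
The equation \eqref{eq} \emph{regularizes} if there are $\beta>0$ and constants $C_q$ such that \eqref{main} holds for every $u^0$ satisfying \eqref{as:data}.
\end{definition}

\noindent In this case $u\in L^\infty_{\rm loc}((0,\infty);BV_{\rm loc}(\R^N))$ almost surely.

\subsection*{Surface integrals.}
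Let $\psi(x)$ be the multiple of $\exp(-\sqrt{1+|x-x_0|^2})$ with integral $1$. No constant below depends on $x_0$. We consider sets $E$ of locally finite perimeter with $\{\xi<0\}\subset E\subset\{\xi<1\}$, and we write the outer normal on the reduced boundary $\p^*E$ as
$$
\nu=(p,J)\in\R^N\times\R .
$$
An \emph{integrand} is a continuous function $F(z,\nu)$ which is positively $1$-homogeneous in $\nu$ and satisfies $|F|\le C|\nu|$. We set
$$
\av{F}_E=\int_{\p^*E}\psi(x)\,F(z,\nu)\,d\HN ,
$$
and we call $E$ admissible if $\av{|\nu|}_E<\infty$. The class of integrands which are $C^2$ for $\nu\ne0$, with derivatives up to order two bounded on $\{|\nu|=1\}$, is denoted by $\cC$.

\subsection*{The scheme.}
The collapse of $E$ is the subgraph
$$
E^\#=\{\xi<u_E(x)\},\qquad u_E(x)=\int_0^1\one_E(x,\xi)\,d\xi .
$$
The function $M_E(x,\xi)=\int_\xi^1(\one_E-\one_{E^\#})\,d\xi'$ is nonnegative, vanishes for $\xi\notin(0,1)$, and satisfies
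\begin{equation}\label{ME}
\one_{E^\#}-\one_E=\p_\xi M_E .
\end{equation}
Let $h=2^{-j}\le1$ and $t_i=ih$, and assume that $E_0=\{\xi<u^0(x)\}$ is admissible. We define
$$
E_t=\Phi_{t_i,t}(E_{t_i})\ \text{ for } t_i\le t<t_{i+1},\qquad
E_{t_{i+1}-}=\Phi_{t_i,t_{i+1}}(E_{t_i}),\qquad E_{t_{i+1}}=(E_{t_{i+1}-})^\#,
$$
and we write
$$
u_h(\cdot,t)=u_{E_t},\qquad m_h=\sum_{i\ge1}M_{E_{t_i-}}\,\delta_{t_i},\qquad \mu_i=\int\psi\,M_{E_{t_i-}}\,dz,
$$
$$
\av{F}_t=\av{F}_{E_t},\qquad \Delta_iF=\av{F}_{t_i}-\av{F}_{t_i-},\qquad P_t=\av{|\nu|}_t,\qquad \Lambda=P_0 .
$$

\section{Some technical results}\label{sec:tech}

\subsection*{The collapse.}
For $\ell=0$ the next lemma is the familiar decrease of the perimeter under Steiner symmetrization. The point is that some dependence on $\xi$ is allowed, and that it costs only the entropy dissipation.

\begin{lemma}\label{lem:collapse}
Let $\Gamma(x,\nu)$ be an integrand which is independent of $\xi$, and convex and $L$-Lipschitz in $\nu$. Let $\ell\in C^2_b(\R^{N+1};\R^N)$ and
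\begin{equation}\label{form}
F(x,\xi,p,J)=\Gamma\big(x,\ p+J\ell(x,\xi),\ J\big).
\end{equation}
If $E$ is admissible, then so is $E^\#$, and
$$
\av{F}_{E^\#}\le\av{F}_E+L\,\|\p_\xi^2\ell\|_\infty\int\psi\,M_E\,dz .
$$
Moreover $\av{|J|}_{E^\#}=1$ and $\int\psi\,|Du_E|\le\av{|\nu|}_E$.
\end{lemma}

\begin{proof}
Let ${\bf v}_E$ be the image of the vector measure $(p+J\ell,J)\,\HN|_{\p^*E}$ under $z\mapsto x$. The Gauss--Green formula gives
$$
{\bf v}_E=\big(-Du_E+\ell_E\,dx,\ dx\big),\qquad \ell_E(x)=\ell(x,0)+\int_0^1\one_E\,\p_\xi\ell\,d\xi .
$$
With $\ell=0$ this yields the bound on $Du_E$, so $E^\#$ is admissible. It also yields $\av{|J|}_{E^\#}=1$, since $J\ge0$ on the boundary of a subgraph.

\smallskip

\noindent We disintegrate $\HN|_{\p^*E}$ with respect to $x$ and use Jensen's inequality on each fibre. With the usual meaning of a $1$-homogeneous function of a measure \cite[Section 2.6]{AFP}, we find
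$$
\int\psi\,\Gamma(x,{\bf v}_E)\le\av{F}_E .
$$
For $E^\#$ there is equality. Indeed, up to an $\HN$-null set, the fibre of $\p^*E^\#$ over $x$ is either one point, or a segment over a jump of $u_E$, on which $J=0$ and $p$ is constant \cite[Section 4.1.5]{GMS}. Finally, ${\bf v}_{E^\#}-{\bf v}_E=(\ell_{E^\#}-\ell_E,0)\,dx$, and $\ell_{E^\#}-\ell_E=-\int M_E\,\p_\xi^2\ell\,d\xi$ by \eqref{ME}.
\end{proof}

\noindent In particular $\Lambda\ge1$ and $\Delta_i|\nu|\le0$. We say that $G$ is \emph{tame} if it is the difference of two integrands in $\cC$ of the form \eqref{form}. Every $G\in\cC$ which is independent of $\xi$ is tame, because $G+C|\nu|$ is convex in $\nu$ for large $C$.

\subsection*{The transport.}
Let $t_i\le t<t_{i+1}$. Since the flow preserves volume, the change of variables formula reads
$$
\av{F}_t=\int_{\p^*E_{t_i}}F(z_t,\nu_t)\,d\HN(z),\qquad z_t=(x_t,\xi_t)=\Phi_{t_i,t}(z),\quad \nu_t=\psi(x_t)\,D\Phi_{t_i,t}(z)^{-T}\nu .
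$$
The pair $(z_t,\nu_t)$ solves the Stratonovich equation with the vector fields
$$
L_k=V_k\cdot D_z+\big(\lambda_k\nu-(DV_k)^T\nu\big)\cdot D_\nu,\qquad \lambda_k=\ba_k\cdot D\log\psi ,
$$
and $\lambda_k$ is bounded together with its derivatives. Let $\cL=L_0+\frac12\sum_{k\ge1}L_k^2$. For $F\in\cC$, It\^o's formula and the stochastic Fubini theorem give
\begin{equation}\label{ito}
\av{F}_t=\av{F}_0+\int_0^t\av{\cL F}_s\,ds+\sum_{k=1}^d\int_0^t\av{L_kF}_s\,dW^k_s+\sum_{0<t_i\le t}\Delta_iF ,
\end{equation}
where $|\av{\cL F}_s|+|\av{L_kF}_s|\le CP_s$. For a smooth field $Y(x,\xi)\in\R^N$, a direct computation shows that
\begin{equation}\label{brackets}
\begin{cases}
L_kJ=-p\cdot\p_\xi\ba_k+(\p_\xi b_k+\lambda_k)J,\\[1mm]
L_k(p\cdot Y)=p\cdot\big([\ba_k,Y]-b_k\p_\xi Y+\lambda_kY\big)+J\,Y\cdot D_xb_k .
\end{cases}
\end{equation}

\begin{lemma}\label{lem:bounds}
Let $T>0$ and $q\ge1$. With constants independent of $h$ and $u^0$, for $s\le t\le T$, and with sums taken over $0<t_i\le T$,

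\noindent {\rm (i)} $\E\sup_{[0,T]}P^q\le C\Lambda^q$ and $\E P_t\le C\,\E P_s$;

\noindent {\rm (ii)} $\E(\sum\mu_i)^2\le C$ and $\E\,m_h(\R^{N+1}\times[0,T])\le C\|u^0\|_1$;

\noindent {\rm (iii)} $\E(\sum|\Delta_iG|)^2\le C_G\Lambda^2$ if $G$ is tame;

\noindent {\rm (iv)} $\E\av{|J|}_t\le1+C\sqrt h\,\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{ito}, the process $P$ solves a linear equation with bounded coefficients and has nonpositive jumps. This gives (i).

\smallskip

\noindent For (ii), consider $\int_{E_t\cap\{\xi>0\}}\psi\,\xi\,dz$. It takes values in $[0,1]$ and jumps by $-\mu_i$ at $t_i$. Between jumps it is an It\^o process with bounded coefficients, because the flow preserves volume and the derivatives of $\psi\xi$ are bounded by $C\psi$. The second bound is obtained in the same way with $1$ in place of $\psi$, since $E_t\cap\{\xi>0\}$ has volume $\|u^0\|_1$.

\smallskip

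\noindent If $F\in\cC$ has the form \eqref{form}, then $\Delta_iF\le C\mu_i$, and hence $\sum|\Delta_iF|\le 2C\sum\mu_i-\sum\Delta_iF$. The last sum is bounded in $L^2$ by $C\Lambda$, in view of \eqref{ito} and (i). This proves (iii).

\smallskip

\noindent Finally, $\av{|J|}_{t_i}=1$, and, given the past up to $t_i$, the expectation of $|\nu_t-\nu_{t_i}|$ is at most $C\sqrt h\,|\nu_{t_i}|$. This and (i) give (iv).
\end{proof}

\noindent The convergence of the scheme is the subject of \cite{GPS}. We give the short argument for the version that we need.

\begin{lemma}\label{lem:conv}
Fix a sample path and a sequence $h\to0$ along which
$$
R_h=\sup_{[0,T]}P+m_h(\R^{N+1}\times[0,T])
$$
is bounded. Then, along a subsequence and for almost every $t\le T$, $u_h(\cdot,t)$ converges in $L^1_{\rm loc}$ to the pathwise entropy solution $u(\cdot,t)$.
\end{lemma}

\begin{proof}
By \eqref{ME}, the indicator function of $E_t\cap\{\xi>0\}$ satisfies \eqref{kinetic} with the measure $m_h$. Thus $t\mapsto\int_{E_t}\rho\,dz$ has uniformly bounded variation for each transported $\rho$. By Helly's theorem and the bound on the perimeters, along a subsequence $E_t$ converges in $L^1_{\rm loc}$ for every $t$, and $m_h\rightharpoonup m$. If $t_i$ is the last grid point with $t_i\le t$, then $\Phi_{t_i,t}$ tends to the identity, so the subgraphs $E_{t_i}$ have the same limit as $E_t$. The limit is therefore the subgraph of a function $u(\cdot,t)$, with $0\le u\le 1$ and $\|u(\cdot,t)\|_1\le\|u^0\|_1$, and \eqref{kinetic} holds.

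\smallskip

\noindent Any limit point of these subgraphs as $t\to0$ is again a subgraph, whose indicator function differs from $\one_{E_0}$ by the $\xi$-derivative of a measure. Integrating in $\xi$, we see that $u(\cdot,t)\to u^0$ in $L^1_{\rm loc}$, and hence in $L^1$. We conclude by uniqueness.
\end{proof}

\subsection*{Negligible integrands.}
Set $\e=\max(\Lambda^{-1},\sqrt h\,)\le1$.

\begin{definition}
An integrand $F$ is \emph{negligible} if there are $C$ and $\gamma\in(0,1]$ such that, for all $h$, $x_0$ and $u^0$ with $\Lambda<\infty$,
$$
\E\int_0^1\av{|F|}_t\,dt\le C\e^\gamma\Lambda .
$$
\end{definition}

\noindent By Lemma \ref{lem:bounds}(iv), $J$ is negligible. Sums of negligible integrands are negligible. If $F$ is negligible and $0<s\le1$, then so is $|F|^s|\nu|^{1-s}$, by H\"older's inequality and Lemma \ref{lem:bounds}(i).

\begin{proposition}\label{prop:reduction}
If $|p|$ is negligible, then \eqref{eq} regularizes.
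\end{proposition}

\begin{proof}
The integrand $|\nu|$ is negligible, say with exponent $\gamma$. By Lemma \ref{lem:bounds}(i), $\E P_\tau\le C\tau^{-1}\e^\gamma\Lambda$ for $0<\tau\le1$, and then
$$
\E P_\tau^q\le(\E P_\tau)^{1/2}(\E P_\tau^{2q-1})^{1/2}\le C\tau^{-1/2}\big(\Lambda^{q-\gamma/2}+h^{\gamma/4}\Lambda^q\big).
$$
Assume first that $u^0\in BV$. The function $H(t)=\limsup_{h\to0}\E P_t^q$ is bounded on bounded intervals. A dyadic time $t$ is a grid point for small $h$. Restarting the scheme there and using Jensen's inequality, we get
$$
H(t+\tau)\le C\tau^{-1/2}H(t)^\kappa,\qquad \kappa=1-\frac{\gamma}{2q}.
$$
Now let $t>0$ be dyadic, $\tau=\min(t,1)$ and $s_j=t-\tau+2^{-j}\tau$. Then $H(s_j)\le C(2^{j+1}/\tau)^{1/2}H(s_{j+1})^\kappa$. We iterate this inequality. Since $\kappa^j\log H(s_j)\to0$, the dependence on $u^0$ disappears, and
$$
H(t)\le\prod_{j\ge0}\big(C\,2^{(j+1)/2}\tau^{-1/2}\big)^{\kappa^j}\le C_q\,\tau^{-q/\gamma}.
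$$
Let $T=t+2$ and $Q_h=\sup_{[t,T]}P^q$. By Lemma \ref{lem:bounds}, $\limsup\E Q_h\le C_q\tau^{-q/\gamma}$ and $\E R_h$ is bounded. For $\delta>0$, the variable $\liminf(Q_h+\delta R_h)$ is almost surely finite. We apply Lemma \ref{lem:conv} along a sequence which attains it and obtain, by lower semicontinuity,
$$
\esssup_{t\le s\le T}\Big(\int\psi\,|Du(\cdot,s)|\Big)^q\le\liminf_{h\to0}(Q_h+\delta R_h).
$$
We take expectations, use Fatou's lemma and let $\delta\to0$. As dyadic times are dense, \eqref{main} follows with $\beta=1/\gamma$. General data are approximated in $L^1$ by $BV$ data, using \eqref{contraction} and lower semicontinuity once more.
\end{proof}

\subsection*{Two ways to differentiate a constraint.}
The first lemma extracts the martingale part of a negligible quantity, and the second extracts its drift.

\begin{lemma}\label{lem:noise}
Let $G$ be tame and negligible and let $1\le k\le d$. Then, for some $\gamma>0$,
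$$
\Big|\,\E\int_0^1\av{L_kG}_t\,dt\,\Big|\le C\e^\gamma\Lambda .
$$
\end{lemma}

\begin{proof}
For $\omega\ge1$, let $dU=dW^k-\omega^2U\,dt$ with $U_0=0$. Then $\|U_t\|_{L^4}\le C/\omega$. The same bound holds for the supremum of $|U|$ over any interval of length $\omega^{-2}$. Adding fourth powers, we find $\|\sup_{[0,1]}|U|\|_{L^4}\le C\omega^{-1/2}$. By \eqref{ito} and the product rule,
$$
\E\int_0^1\av{L_kG}_t\,dt=\E\Big[U_1\av{G}_1-\int_0^1U_t\av{\cL G}_t\,dt-\sum_{t_i\le1}U_{t_i}\Delta_iG\Big]+\omega^2\,\E\int_0^1U_t\av{G}_t\,dt .
$$
The first expectation on the right is at most $C\omega^{-1/2}\Lambda$ in absolute value, by Lemma \ref{lem:bounds}(i) and (iii). If $G$ is negligible with exponent $\gamma'$, the last term is bounded by
$$
C\omega^2\Big(\E\int_0^1U_t^2P_t\,dt\Big)^{1/2}\Big(\E\int_0^1\av{|G|}_t\,dt\Big)^{1/2}\le C\omega\,\e^{\gamma'/2}\Lambda .
$$
It remains to take $\omega=\e^{-\gamma'/3}$.
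\end{proof}

\noindent Let $Y(x,\xi)\in\R^N$ be smooth and periodic in $x$. We consider two situations:
\begin{equation}\label{cases}
\begin{cases}
g=J,\quad\text{or}\\
g=p\cdot Z(x)\ \text{ with $Z$ smooth and periodic, and $Y$ is independent of $\xi$.}
\end{cases}
\end{equation}
For $K\ge0$ let
\begin{equation}\label{FK}
F_K=\big(|p+KgY|^2+J^2+g^2\big)^{1/2}.
\end{equation}
This integrand has the form \eqref{form}, with $\Gamma=(|p|^2+2J^2)^{1/2}$ and $\ell=KY$ in the first case, and with $\Gamma=F_K$ and $\ell=0$ in the second. In both cases $\Delta_iF_K\le CK\mu_i$. We have $|F_K-F_0|\le CK|g|$ and
$$
F_K-F_0=g\,\Theta_K,\qquad \Theta_K=\frac{2K\,p\cdot Y+K^2g\,|Y|^2}{F_K+F_0}.
$$
Let $K\ge1$. Since $F_K\ge|\nu|/(CK)$, we have $F_K\in\cC$, with first derivatives $O(K)$ and second derivatives $O(K^3)$ on $\{|\nu|=1\}$. Consequently
\begin{equation}\label{Theta}
\Big|\Theta_K-K\,\frac{p\cdot Y}{F_0}\Big|\le CK^2\frac{|g|}{|\nu|},\qquad |\Theta_K|+|L_k\Theta_K|+|\cL\Theta_K|\le CK^5 .
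\end{equation}

\begin{lemma}\label{lem:drift}
Assume \eqref{cases}, and let $\kappa(z)$ be continuous and bounded, with $\inf\kappa>0$. If
$$
\mathcal N=|g|+\sum_{k=1}^d|L_kg|+|\cL g+\kappa\,p\cdot Y|
$$
is negligible, then $p\cdot Y$ is negligible.
\end{lemma}

\begin{proof}
Write $B=(p\cdot Y)^2/|\nu|$. By \eqref{Theta}, for some $c>0$,
$$
\cL F_K=\cL F_0+\Theta_K\,\cL g+\sum_{k\ge1}L_kg\,L_k\Theta_K+g\,\cL\Theta_K\le C|\nu|-cKB+CK^5\mathcal N .
$$
We compute the expectation of $t\av{F_K}_t$ at $t=1$ from \eqref{ito}. Since $0\le F_K\le C|\nu|+CK\mathcal N$ and $\Delta_iF_K\le CK\mu_i$, Lemma \ref{lem:bounds} gives
$$
cK\,\E\int_0^1t\av{B}_t\,dt\le C\Lambda+CK^5\e^\gamma\Lambda+CK,
$$
where $\gamma$ is the exponent of $\mathcal N$. For $K=\e^{-\gamma/5}\le\Lambda$ the right side is at most $C\Lambda$. Splitting the time integral at $K^{-1/2}$, we get $\E\int_0^1\av{B}_t\,dt\le CK^{-1/2}\Lambda$. Hence $B$ is negligible, and so is $|p\cdot Y|=B^{1/2}|\nu|^{1/2}$.
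\end{proof}

\subsection*{The basic constraints.}
Let
\begin{equation}\label{Y}
Y_k=\p_\xi\ba_k\quad(1\le k\le d),\qquad Y_0=\p_\xi\ba_0+\frac12\sum_{k=1}^d\big([\ba_k,Y_k]-b_k\,\p_\xi Y_k\big).
\end{equation}

\begin{lemma}\label{lem:primary}
The integrands $p\cdot Y_0,\dots,p\cdot Y_d$ are negligible.
\end{lemma}

\begin{proof}
Let $k\ge1$, and take $g=J$ and $Y=Y_k$ in \eqref{FK}. The integrand $G=F_1-F_0=J\Theta_1$ is tame and negligible. By \eqref{brackets} and \eqref{Theta},
$$
L_kG=-\frac{(p\cdot Y_k)^2}{F_0}+O(|J|).
$$
Lemma \ref{lem:noise} shows that $(p\cdot Y_k)^2/|\nu|$, and hence $p\cdot Y_k$, is negligible. It now follows from \eqref{brackets} that $L_kJ$ is negligible for $k\ge1$, and that
$$
\cL J=-p\cdot Y_0+O\Big(|J|+\sum_{k\ge1}|p\cdot Y_k|\Big).
$$
We conclude by Lemma \ref{lem:drift} with $g=J$, $Y=Y_0$ and $\kappa=1$.
\end{proof}

\section{The regularizing effect}\label{sec:main}

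\subsection*{The result.}
Let $d\ge1$. We denote by $y=(x,n)$ the points of $\M=\mathbb T^N\times\mathbb S^{N-1}$, where $n$ stands for the direction of $p$. The degenerate set is
$$
S=\big\{(y,\xi)\in\M\times[0,1]:\ n\cdot Y_k(x,\xi)=0\ \text{ for } 0\le k\le d\big\}.
$$
At the level $\xi$, the $k$-th Brownian motion moves $y$ with the velocity
$$
X_k(y,\xi)=\big(\ba_k(x,\xi),\ -({\rm Id}-n\otimes n)\,D_x\ba_k(x,\xi)^Tn\big)\in T_y\M .
$$

\begin{definition}\label{def:trap}
A \emph{trap} is a nonempty analytic submanifold $\mathcal T\subset\M$, not necessarily closed, together with $I\le 2dN$ analytic functions $\xi_i:\mathcal T\to[0,1]$ and analytic weights $\theta_i>0$ with $\sum_{i=1}^I\theta_i=1$, such that, for all $y\in\mathcal T$,
$$
(y,\xi_i(y))\in S\quad(1\le i\le I),\qquad \sum_{i=1}^I\theta_i(y)\,X_k(y,\xi_i(y))\in T_y\mathcal T\quad(1\le k\le d).
$$
\end{definition}

\noindent In other words, on a trap one can choose, and mix, degenerate levels in such a way that the noise does not push $y$ out.

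\begin{theorem}\label{th:main}
Assume \eqref{as:flux} and that the fluxes are analytic. If there is no trap, then \eqref{eq} regularizes.
\end{theorem}

\subsection*{The proof.}
We embed $\M$ analytically in $\R^{3N}$. By a definable set or function we mean a globally subanalytic one. This class contains the analytic functions on $\M\times[0,1]$ and is stable under first order definitions. We use the following facts; see \cite[Section 4 and Appendix C]{DM}.

\smallskip

\noindent (D1) Outside a closed definable subset of lower dimension, a definable set is an analytic manifold, and a given definable map on it is analytic. Taking the closure does not change the dimension. A definable family of nonempty sets has a definable selection.

\noindent (D2) A definable function of $s\in(0,1]$ is $O(s^{-j})$ as $s\to0$, for some $j$. If $\varphi$ and $\varphi'$ are continuous and definable on a compact set, and $\varphi'$ vanishes wherever $\varphi$ does, then $|\varphi'|\le C|\varphi|^{1/j}$ for some $j$ (the \L ojasiewicz inequality).

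\noindent (D3) Every closed definable subset of $\R^{3N}$ is the zero set of a nonnegative definable $C^2$ function.

\smallskip

\noindent Let $\Sigma_0$ be the projection of $S$ on $\M$. For $\Sigma\subset\Sigma_0$ we write $S_\Sigma=\{(y,\xi)\in S:y\in\Sigma\}$. The empty set has dimension $-1$.

\begin{lemma}\label{lem:geom}
Assume that there is no trap, and let $\Sigma\subset\Sigma_0$ be nonempty, compact and definable. There are a compact definable set $\Sigma'\subset\Sigma$ with $\dim\Sigma'<\dim\Sigma$, and definable $C^2$ functions $g_1,\dots,g_d$ vanishing on $\Sigma$, such that
$$
\varphi(y,\xi)=\sum_{k=1}^dX_k(y,\xi)\cdot Dg_k(y)
$$
vanishes on $S_{\Sigma'}$ and is positive on $S_{\Sigma\setminus\Sigma'}$.
\end{lemma}

\begin{proof}
By (D1) there is an analytic manifold $M_0$, definable and relatively open in $\Sigma$, with $\dim(\Sigma\setminus M_0)<\dim M_0=\dim\Sigma$. For $y\in M_0$, let $\Pi_y$ be the orthogonal projection on $(T_yM_0)^\perp$ and
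$$
\mathcal K(y)=\conv\big\{(\Pi_yX_1(y,\xi),\dots,\Pi_yX_d(y,\xi)):\ (y,\xi)\in S\big\}.
$$
This is a nonempty compact convex set in a space of dimension at most $d(2N-1)$. By Carath\'eodory's theorem, combinations of at most $2dN$ points suffice, and so the family $\mathcal K$ is definable.

\smallskip

\noindent The set where $0\in\mathcal K(y)$ has dimension less than $\dim\Sigma$. Otherwise, by (D1), the levels and the weights which represent $0$ could be chosen analytic on an open subset of $M_0$. After shrinking this subset and discarding the weights that vanish identically, we would have a trap.

\smallskip

\noindent Let $\eta(y)=(\eta_1,\dots,\eta_d)$ be the point of $\mathcal K(y)$ closest to $0$. By (D1) there is a compact definable $\Sigma'$, containing $\Sigma\setminus M_0$ and of dimension less than $\dim\Sigma$, such that $\eta$ is analytic and does not vanish on $M=\Sigma\setminus\Sigma'$. By convexity,
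\begin{equation}\label{separation}
\sum_kX_k(y,\xi)\cdot\eta_k(y)\ge|\eta(y)|^2>0\qquad\text{on } S_M .
\end{equation}

\noindent Let $O$ be the set of points at distance less than $1$ from $\Sigma$ near which the nearest point projection $\varpi$ on $\Sigma$ is single valued, of class $C^2$, and has values in $M$. This set is open, bounded and definable, and $O\cap\Sigma=M$. The functions
$$
\tilde g_k(y)=\eta_k(\varpi(y))\cdot(y-\varpi(y))
$$
are $C^2$ on $O$. On $M$ they vanish and $D\tilde g_k=\eta_k$. By (D3), choose $\phi$ with zero set $\R^{3N}\setminus O$. The sets $\{\phi\ge s\}$ are compact in $O$. Hence, by (D2), the $\tilde g_k$ and their first two derivatives are bounded by $C\phi^{-j}$ for some $j$. The functions $g_k=\phi^{j+3}\tilde g_k$, extended by $0$, are then $C^2$ and vanish on $\Sigma$. Their gradients are $0$ on $\Sigma'$ and $\phi^{j+3}\eta_k$ on $M$. We conclude by \eqref{separation}.
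\end{proof}

\begin{proof}[The proof of Theorem \ref{th:main}]
We show that the area concentrates near sets of smaller and smaller dimension.

\smallskip

\noindent {\it The general set up.} A continuous function $\varphi$ on $\M\times[0,1]$ is called negligible if the integrand $|p|\,\varphi(x,p/|p|,\xi)$ is. A compact definable subset of $\M\times[0,1]$ is called a \emph{carrier} if it is the zero set of a continuous, definable and negligible function. By the \L ojasiewicz inequality, every continuous definable function which vanishes on a carrier is negligible. Lemma \ref{lem:primary} shows that $S=S_{\Sigma_0}$ is a carrier.

\smallskip

\noindent {\it The reduction of the dimension.} Suppose that $S_\Sigma$ is a carrier, where $\Sigma\subset\Sigma_0$ is nonempty, compact and definable. Let $\Sigma'$, $g_k$ and $\varphi$ be given by Lemma \ref{lem:geom}. We claim that $S_{\Sigma'}$ is a carrier.

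\smallskip

\noindent The functions $g_k$ and the negative part $\varphi_-$ vanish on $S_\Sigma$, so they are negligible. Take $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and set
$$
G_k(x,\nu)=|p|\,g_k(x,p/|p|)\,\zeta(J/|\nu|).
$$
These integrands belong to $\cC$ and do not depend on $\xi$. Hence they are tame, and they are negligible. Near $J=0$ they do not depend on $J$, and at $J=0$ we have $L_kp=\lambda_kp-(D_x\ba_k)^Tp$. It follows that
$$
\sum_{k=1}^dL_kG_k=|p|\,\varphi(x,p/|p|,\xi)+O\Big(|J|+|p|\sum_k|g_k(x,p/|p|)|\Big).
$$
Lemma \ref{lem:noise} gives $\E\int_0^1\av{|p|\varphi}_t\,dt\le C\e^\gamma\Lambda$ for some $\gamma>0$. Therefore $\varphi_+=\varphi+\varphi_-$ is negligible, and so is $\varphi_++\dist(\cdot,S_\Sigma)$. The zero set of this function is $S_{\Sigma'}$, which proves the claim.

\smallskip

\noindent {\it The conclusion.} After at most $2N$ steps we find that the empty set is a carrier. Thus the constant $1$, that is the integrand $|p|$, is negligible, and Proposition \ref{prop:reduction} applies.
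\end{proof}

\section{Generic fluxes}\label{sec:generic}

\subsection*{The result.}
We say that a flux $\A$ has \emph{no stagnation points} if
\begin{equation}\label{nostag}
0\notin\conv\{\p_\xi\A(x,\xi):0\le\xi\le1\}\qquad\text{for every } x .
\end{equation}
This is an open condition. It holds, for instance, when one component of $\p_\xi\A$ is positive. For a homogeneous flux it can always be achieved by passing to a moving frame.

\smallskip

\noindent Let $\mathcal P_D$ be the finite dimensional space of fluxes ${\bf B}(x,u)$ which are trigonometric polynomials in $x$ and polynomials in $u$, of degree at most $D$ in each variable, and which vanish for $u=0$ and $u=1$.

\begin{theorem}\label{th:generic}
Let $N\ge1$ and $d\ge1$. There is $D_0=D_0(N,d)$ with the following property. Let $\A_0,\dots,\A_d$ be any analytic fluxes satisfying \eqref{as:flux}, and let $D\ge D_0$. Then, for Lebesgue almost every ${\bf B}\in\mathcal P_D$ such that $\A_1+{\bf B}$ has no stagnation points, the equation \eqref{eq} with $\A_1+{\bf B}$ in place of $\A_1$ regularizes.
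\end{theorem}

\noindent The equation of \cite{LPS14} is the case $d=1$, $\A_0=0$. To regularize a given deterministic flux $\A_0$ by a small noise, take $\A_1=\delta u\,e_1$ with $\delta>0$ small, and ${\bf B}$ smaller still.

\subsection*{The proof.}
By Theorem \ref{th:main} it suffices to show that the fluxes $\A=\A_1+{\bf B}$ which satisfy \eqref{nostag} and admit a trap form a null set. We drop the index $1$ from $\ba$, $b$ and $V$. Note that, by \eqref{Y},
\begin{equation}\label{Y0}
Y_0=\tfrac12\big((V\cdot D_z)\p_\xi\ba-D_x\ba\;\p_\xi\ba\big)+\text{a field independent of }{\bf B}.
\end{equation}

\smallskip

\noindent {\it A trap gives an overdetermined curve.} We follow an integral curve of the tangent field $\sum\theta_iX_1(\cdot,\xi_i)$ on the trap, and we undo the normalization of $n$. This gives analytic functions $x$, $p\neq0$, $\xi_i$ and $\theta_i$ of a real variable $w$ such that, with $\gamma_i=(x,\xi_i)$,
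\begin{align}
\dot x&=\sum_i\theta_i\,\ba(\gamma_i),\label{c1}\\
\dot p_j&=-\sum_i\theta_i\;p\cdot\p_{x_j}\ba(\gamma_i),\label{c2}\\
p\cdot\p_\xi\ba(\gamma_i)&=0,\label{c3}\\
p\cdot Y_0(\gamma_i)&=0.\label{c4}
\end{align}
Differentiating \eqref{c1} and using \eqref{c2} and \eqref{c3}, we also get
\begin{equation}\label{c5}
\frac{d}{dw}(p\cdot\dot x)=\sum_i\dot\theta_i\;p\cdot\ba(\gamma_i).
\end{equation}
By \eqref{nostag}, $\dot x\ne0$. We merge identical levels, relabel the coordinates and restrict to a smaller interval, centered at $w=0$. By analyticity we may then assume that:

\smallskip

\noindent -- $\dot x_1\ne0$, and the $\xi_i$ are pairwise distinct;

\noindent -- either $\theta=(\theta_1,\dots,\theta_I)$ is constant, or $\dot\theta\ne0$;

\noindent -- each $\xi_i$ is identically $0$, identically $1$, or \emph{interior}, that is with values in $(0,1)$;

\noindent -- for each interior level, $V(\gamma_i)$ is either nowhere or everywhere a multiple of $\dot\gamma_i$.

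\smallskip

\noindent When $V(\gamma_i)$ is everywhere a multiple of $\dot\gamma_i$, we have
\begin{equation}\label{c6}
\big(e_1\cdot\ba(\gamma_i)\big)\,\dot\xi_i+b(\gamma_i)\,\dot x_1=0 .
\end{equation}
These alternatives define finitely many types of curves, and we fix one type. Let $I'$ be the number of interior levels. We retain the equations \eqref{c1}, \eqref{c2} for $j\ge2$, \eqref{c3} and \eqref{c5}. For each interior level we retain one more: \eqref{c4} if $V(\gamma_i)$ is nowhere a multiple of $\dot\gamma_i$, and \eqref{c6} otherwise. This makes
$$
\mathsf n=2N+I+I'\le6dN
$$
scalar equations. The unknowns $x$, $p$, $\xi_i$, $\theta_i$ amount to at most $2N+I'+(I-1)=\mathsf n-1$ scalar functions.

\smallskip

\noindent {\it The count of jets.} Let $r=12dN$. The $(r+2)$-jets at $w=0$ of the curves of the given type lie in a manifold $\mathcal J$ of dimension at most $(r+3)(\mathsf n-1)$, which is less than $(r+1)\mathsf n$. The Taylor coefficients up to order $r$ of the retained equations define a smooth map
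$$
\Psi:\mathcal J\times\mathcal P_D\to\R^{(r+1)\mathsf n}.
$$
We restrict $\Psi$ to the open set where the open conditions of the type hold at $w=0$. We show below that it is a submersion there. Its zero set is then a manifold of dimension less than $\dim\mathcal P_D$. The projection of this manifold on $\mathcal P_D$ is a null set, and the theorem follows.

\smallskip

\noindent {\it The variations of the flux.} The map $\Psi$ depends on ${\bf B}$ only through its $(r+3)$-jets at the distinct points $\gamma_i(0)$. By Hermite interpolation, if $D\ge D_0(N,d)$, these jets can be prescribed independently. The only restriction is that, when $\xi_i\equiv0$ or $\xi_i\equiv1$, the jet must be that of a function vanishing on $\{\xi=\xi_i\}$. We may therefore use any smooth local variations with this property.

\smallskip

\noindent Represent a point of $\mathcal J$ by its Taylor polynomial. Since $\dot x_1\neq0$, we can use near $\gamma_i(0)$ the coordinates $w=w(x_1)$, $x_j'=x_j-x_j(w)$ for $j\ge2$, and $\eta=\xi-\xi_i(w)$. Consider the variation
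$$
\delta\A=\eta\,\alpha^i_0(w)+\frac{\eta^2}{2}\,\alpha^i_1(w)+\eta\sum_{j\ge2}x_j'\,\alpha^i_j(w)+\kappa^i(w)\int_0^\eta Q^i(x',s)\,ds+\zeta^i(w)\,e_1 .
$$
Here $\alpha^i_j$ and $\kappa^i$ are $\R^N$-valued, $Q^i$ is a quadratic form, and $\zeta^i$ is a scalar function, which is taken to be $0$ unless the level is interior. Along $\gamma_i$ we have
$$
\delta\ba=\alpha^i_0,\qquad\p_\xi\delta\ba=\alpha_1^i,\qquad\p_{x_j}\delta\ba=\alpha^i_j\quad(j\ge2).
$$

\smallskip

\noindent {\it The surjectivity.} We show that the variations of the retained equations can be prescribed one after the other, as arbitrary smooth functions of $w$. No step disturbs the previous ones.

\smallskip

\noindent If $\dot\theta\ne0$, then $\theta$ and $\dot\theta$ are linearly independent, because $\sum\theta_i=1$ and $\sum\dot\theta_i=0$. Hence the $\alpha_0^i$ produce arbitrary variations of \eqref{c1} and \eqref{c5}. If $\theta$ is constant, \eqref{c5} does not involve the flux. We then prescribe its variation by varying the jet of $p_1$, which is possible since $\dot x_1\ne0$, and we use the $\alpha_0^i$ for \eqref{c1}. Next, since $p\ne0$, the $\alpha_j^i$ with $j\ge2$ take care of \eqref{c2}, and the $\alpha_1^i$ of \eqref{c3}.

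\smallskip

\noindent It remains to treat the additional equation of each interior level. The function $\zeta^i$ changes the left side of \eqref{c6} by $\dot\zeta^i$, which is arbitrary. In the case of \eqref{c4}, let $V^\perp$ be the $(x',\eta)$-component of $V(\gamma_i)$ in the new coordinates. It is not zero, since $V(\gamma_i)$ is not tangent to $\gamma_i$. The term containing $\kappa^i$ vanishes to third order on $\gamma_i$. By \eqref{Y0}, it changes the left side of \eqref{c4} by
$$
\tfrac12\,(p\cdot\kappa^i)\;D^2Q^i(V^\perp,e_\eta),
$$
where $e_\eta$ is the unit vector in the direction of $\eta$. As $V^\perp$ and $e_\eta$ are both nonzero, $Q^i$ can be chosen so that the last factor does not vanish at $w=0$. This variation is then arbitrary too, and $\Psi$ is a submersion. \qed

\subsection*{An example.}
For the first equation in \eqref{examples} we have $\ba=\xi e_1+\sigma(x_1)$, $Y_1=e_1$ and $Y_0=-\frac12\sigma'(x_1)$. A solution of \eqref{c1}--\eqref{c4} would have $\dot x_1\ge1$, $p_1=0$, $p_2,\dots,p_N$ constant, and $p\cdot\sigma'(x_1)=0$ on an interval. This forces $p=0$. Hence there is no trap, and the equation regularizes.

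\section{Transport noise and deterministic equations}\label{sec:transport}

\subsection*{Transport noise.}
Let $c,\sigma_1,\dots,\sigma_d$ be smooth, periodic and divergence free vector fields. Let $f$ be smooth, with $f''\ne0$ on $[0,1]$, and consider
\begin{equation}\label{transport}
du+\dv\big(f(u)\,c(x)\big)\,dt+\sum_{k=1}^d\sigma_k\cdot Du\circ dW^k=0 .
\end{equation}
Let $\mathcal B$ be the family consisting of $c$ and of all the brackets $[\sigma_{k_1},[\dots,[\sigma_{k_j},c]\dots]]$, and let $\cD(x)$ be the span of $\{Z(x):Z\in\mathcal B\}$.

\begin{theorem}\label{th:transport}
{\rm (i)} If $\cD(x)=\R^N$ for every $x$, then \eqref{transport} regularizes.

\noindent {\rm (ii)} Assume that the fields are analytic and that $f'(0)=0$. If $\cD(x)\ne\R^N$ for every $x$, then \eqref{transport} does not regularize. If the Lie algebra generated by the $\sigma_k$ spans $\R^N$ at every point, then $\dim\cD(x)$ is constant, so that \eqref{transport} regularizes if and only if $\cD(0)=\R^N$.
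\end{theorem}

\begin{proof}
{\it The sufficiency.} Here $Y_0=f''(\xi)c(x)$, so $p\cdot c$ is negligible by Lemma \ref{lem:primary}. Suppose that $p\cdot Z$ is negligible for some $Z\in\mathcal B$, and let $Z'=[\sigma_k,Z]$. The integrand $G=(p\cdot Z)(p\cdot Z')/|\nu|$ is tame and negligible, and by \eqref{brackets}
$$
L_kG=\frac{(p\cdot Z')^2}{|\nu|}+O(|p\cdot Z|).
$$
By Lemma \ref{lem:noise}, $p\cdot Z'$ is negligible. By compactness, finitely many elements of $\mathcal B$ span $\R^N$ at every point. Hence $|p|$ is negligible, and Proposition \ref{prop:reduction} gives (i).

\smallskip

\noindent {\it The invariance of $\cD$.} Assume now that the fields are analytic. Let $\phi^s$ be the flow of a linear combination of the $\sigma_k$, and let $Z\in\mathcal B$. The function $s\mapsto D\phi^s(x)^{-1}Z(\phi^s(x))$ is analytic, and its Taylor coefficients at $0$ lie in $\cD(x)$. Thus $D\phi^s(x)$ maps $\cD(x)$ onto $\cD(\phi^s(x))$. Together with the Chow--Rashevskii theorem, this gives the claim about $\dim\cD$. By the Wong--Zakai theorem, the flow $\phi_t$ of $dx=\sum\sigma_k(x)\circ dW^k$ satisfies
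$$
c_t(x):=D\phi_t(x)^{-1}c(\phi_t(x))\in\cD(x).
$$
We have $\Phi_{0,t}(x,\xi)=(\phi_t(\Xi_t(x,\xi)),\xi)$, where $\dot\Xi_t=f'(\xi)c_t(\Xi_t)$ and $\Xi_0=x$. Since $f'(0)=0$,
\begin{equation}\label{Xi}
\Xi_t(x,0)=x,\qquad\p_\xi\Xi_t(x,0)=f''(0)\int_0^tc_s(x)\,ds\in\cD(x).
\end{equation}

\smallskip

\noindent {\it The oscillating solutions.} There is a random time $T_0>0$ before which $\|\Xi_t-x\|_{C^2}\le1$ and $\|\phi_t-x\|_{C^1}\le1/2$. Divide $[0,1]^N$ into cubes of side $r$ with centers $x_j$, and choose unit vectors $n_j\perp\cD(x_j)$. Fix a nonzero function $0\le\zeta\in C_c^\infty((-\frac12,\frac12)^N)$, and let
$$
u^0(x)=r^2\sum_j\zeta\Big(\frac{x-x_j}{r}\Big)\big(1+\sin(r^{-5/2}\,n_j\cdot x)\big).
$$
In the $j$-th cube $Du^0=O(r^{-1/2})\,n_j+O(r)$, and $\int|Du^0|\ge r^{-1/2}/C$. Let $t\le T_0$. At the point $(x,u^0(x))$ we have $D_x\Xi_t={\rm Id}+O(r^2)$ and $\p_\xi\Xi_t=\p_\xi\Xi_t(x_j,0)+O(r)$. By \eqref{Xi}, the Jacobian of $x\mapsto\Xi_t(x,u^0(x))$ is
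$$
\det D_x\Xi_t\,\big(1+Du^0\cdot(D_x\Xi_t)^{-1}\p_\xi\Xi_t\big)=1+O(r^{1/2}).
$$
This map is the identity outside $[0,1]^N$, so it is a diffeomorphism for small $r$. Thus $\Phi_{0,t}(E_0)$ remains a subgraph up to time $T_0$, and it gives the pathwise entropy solution, with $m=0$. This solution is supported in a fixed ball, and its graph is a uniformly bi-Lipschitz image of that of $u^0$. Its total variation is therefore at least $r^{-1/2}/C-C$. Letting $r\to0$, we contradict \eqref{main} for any $t$ with $\mathbb P(T_0>2t)>0$.
\end{proof}

\noindent The last step also applies to $du+\dv\A(u)\circ dW=0$, with $\phi_t=x+\ba(0)W_t$, $\Xi_t=x+(\ba(\xi)-\ba(0))W_t$ and $\cD=\R\,\ba'(0)$. Hence this equation never regularizes when $N\ge2$, and the dependence on $x$ in Theorem \ref{th:generic} is indispensable.

\subsection*{Deterministic equations.}
For $d=0$, Lemma \ref{lem:noise} is not available, but Lemma \ref{lem:drift} can be iterated.

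\begin{theorem}\label{th:det}
Assume \eqref{as:flux} and $d=0$. Suppose that there are smooth periodic fields $Z_1(x),\dots,Z_r(x)$, spanning $\R^N$ at every point, such that on $\R^N\times[0,1]$
$$
\p_\xi\ba_0=\kappa_1Z_1,\qquad[\ba_0,Z_j]=\kappa_{j+1}Z_{j+1}+\sum_{i\le j}\kappa_{ij}Z_i\quad(1\le j<r),
$$
where the coefficients are continuous functions of $(x,\xi)$, periodic in $x$, and $\kappa_1,\dots,\kappa_r$ do not vanish. Then $u_t+\dv\A_0(x,u)=0$ regularizes.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:primary}, $p\cdot Z_1$ is negligible. Suppose that $p\cdot Z_i$ is negligible for $i\le j$, and let $g=p\cdot Z_j$. By \eqref{brackets}, $L_0g-\kappa_{j+1}\,p\cdot Z_{j+1}$ is negligible. As $\kappa_{j+1}$ has a constant sign, Lemma \ref{lem:drift} applies with $\kappa=|\kappa_{j+1}|$ and $Y=-{\rm sgn}(\kappa_{j+1})Z_{j+1}$, and $p\cdot Z_{j+1}$ is negligible. By induction $|p|$ is negligible, and we conclude by Proposition \ref{prop:reduction}.
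\end{proof}

\subsection*{The remaining examples.}
For the field $\sigma$ in \eqref{examples} and $j\ge1$ we have
$$
[\xi e_1+\sigma,e_1]=-\sigma',\qquad[\xi e_1+\sigma,\sigma^{(j)}]=(1+\xi)\,\sigma^{(j+1)} .
$$
If $p\ne0$ and $p_1=0$, then $p\cdot\sigma'$ is a nonzero solution of a linear differential equation of order $2N-2$ with constant coefficients. Hence $e_1,\sigma',\dots,\sigma^{(2N-2)}$ span $\R^N$ at every point. Theorem \ref{th:transport}(i) now applies to the second equation in \eqref{examples} (take $\xi=0$ in the brackets), and Theorem \ref{th:det} applies to the third.

\end{document}
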